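\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\g}{\mathbf g}
\newcommand{\X}{\mathbf X}
\newcommand{\Z}{\mathbf Z}
\newcommand{\G}{\mathbf G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\argmin}{argmin}

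\title{Thin shells characterize Gaussian universality\\ in structured signal recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider recovery of a structured signal in $\R^d$ from $m\asymp d$ independent non-linear measurements, and determine the isotropic designs for which least squares behaves exactly as it does with Gaussian data. The only tail assumption is uniform integrability of the squared response and of the squared one-dimensional marginals. We prove that all penalized least squares problems over bounded sets, convex or not, have asymptotically the same value as in the Gaussian linear model if and only if all orthogonal projections of the measurement vector concentrate in thin shells. The coordinates may be dependent and the marginals need not be close to normal. It follows that Gordon's escape theorem with its sharp constant, the phase transition for stable convex recovery, and the exact error of the generalized Lasso extend to log-concave, rank-one and four-wise independent measurements, and to i.i.d. entries with finite variance. The proof rests on a structure theorem: a vector with thin shells deviates from the Gaussian law only through $e^{o(d)}$ directions.
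\end{abstract}

\section{Introduction.}

Suppose that we observe independent copies $(\x_1,y_1),\ldots,(\x_m,y_m)$ of a pair $(\x,y)\in\R^d\times\R$ that follows the \emph{single index model}
\begin{equation}\label{model}
y=f(\ip{\x}{\theta_*},\delta).
\end{equation}
Here $\theta_*$ is an unknown unit vector, the link $f$ is unknown, and the noise $\delta$ is independent of $\x$. Prior information such as sparsity or low rank is expressed by a set $\Theta\subseteq\R^d$ containing $\eta\theta_*$, where $\eta=\E\, y\ip{\x}{\theta_*}$. If $\X$ is the matrix with rows $\x_i^T$ and $\y=(y_1,\ldots,y_m)^T$, the generalized Lasso is
\begin{equation}\label{lasso}
\widehat\theta\in\argmin_{\theta\in\Theta}\|\y-\X\theta\|_2 .
\end{equation}

For Gaussian $\x$ this estimator is well understood. Building on an observation of Brillinger \cite{Br}, Plan and Vershynin \cite{PV} bounded $\|\widehat\theta-\eta\theta_*\|_2$ by a multiple of $\omega/\sqrt m$, where $\omega$ is the Gaussian mean width of the descent cone of $\Theta$. When $m$ is proportional to $d$, the constants are known too. Recovery from linear measurements has a phase transition at $m=\omega^2$ \cite{Go,ALMT}. Above it, the worst-case error is asymptotic to
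\begin{equation}\label{sharp}
\frac{\sigma\,\omega}{\sqrt{m-\omega^2}},\qquad \sigma^2=\E y^2-\eta^2,
\end{equation}
see \cite{OTH,TAH}. Plan and Vershynin asked whether their guarantee survives for non-Gaussian matrices. Earlier, Donoho and Tanner \cite{DT} had observed the Gaussian phase transition in simulations with many other ensembles and asked for a description of its universality class.

Goldstein, Minsker and Wei \cite{GMW} obtained the rate $\omega/\sqrt m$ for heavy-tailed designs with elliptical symmetry, using truncation and the consistency result of \cite{LD}. Designs without this symmetry are treated in \cite{ALPV,GW}, at the price of a bias term and unspecified constants. Sharp results are known mainly for matrices with independent entries \cite{BLM,OT,HS}. In particular, Oymak and Tropp \cite{OT} proved universality of the restricted minimum singular value for independent symmetric entries with more than four moments. For dependent coordinates, Hu and Lu \cite{HL} and Montanari and Saeed \cite{MS} derive universality from a central limit theorem for $\ip{\x}{\theta}$ that is uniform over the relevant parameters. This hypothesis restricts $\Theta$, has to be verified model by model, and can fail \cite{WHLFM}. Other results concern particular regularizers or dependence structures \cite{ASH,LS,DSL}.

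The corresponding question for the spectrum of $\X^T\X$ has a complete answer. The Marchenko--Pastur law holds for all projections $P\x$ exactly when $\|P\x\|_2^2=\tr P+o_P(d)$ for all $P$ \cite{BZ,PP,Ya}. Under closely related assumptions the smallest eigenvalue also has its Gaussian limit \cite{CT}.

Our main result is that \emph{this thin-shell condition is also necessary and sufficient for universality of least squares over arbitrary bounded sets}, as long as second moments are uniformly integrable (Theorem \ref{thm:univ}). Nothing is assumed about the relation between the set and the design. In particular, we obtain \eqref{sharp} with its exact constant (Theorem \ref{thm:error} and Corollary \ref{cor:sim}) and the phase transition at $m=\omega^2$ (Corollary \ref{cor:pt}). To our knowledge, these statements are new even for general log-concave measurements and for i.i.d. entries with only a finite variance.

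Thin shells are known to make \emph{most} marginals of $\x$ nearly normal. That is not enough here, since a structured set may consist entirely of atypical directions. We show instead that all failures of normality are caused by correlation with a fixed set of $e^{o(d)}$ directions (Theorem \ref{thm:struct}). For independent entries these are the coordinate axes, and the argument of \cite{OT} separates the large coordinates of a vector from the rest. Theorem \ref{thm:struct} makes such a separation possible when there are no preferred coordinates.

Unlike those of \cite{GMW}, our recovery results are asymptotic and need $m\gtrsim d$. For $m\ll d$, heavy tails can destroy Gaussian-width bounds even up to constants \cite{LM,Zh}.

\section{Definitions and background material.}

We write $B_2^d$ and $\Sp^{d-1}$ for the Euclidean unit ball and sphere, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. The letters $\g,\mathbf h$ and $\G$ denote standard Gaussian vectors and matrices of suitable size, independent of everything else.

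\subsection{Isotropic vectors and thin shells.}

A random vector $\x\in\R^d$ is \emph{isotropic} if $\E\x\x^T=I$. Its coordinates are then orthonormal in $L_2$, so Bessel's inequality gives
\begin{equation}\label{bessel}
\|\E\, U\x\|_2^2\le\E|U|^2\qquad\text{for every complex random variable }U\in L_2.
\end{equation}

\begin{definition}[Thin-shell defect]
For an isotropic $\x$, set
\[
\Delta(\x)=\frac1d\,\sup_P\ \E\Big|\,\|P\x\|_2^2-\tr P\,\Big|,
\]
where the supremum is over all orthogonal projections in $\R^d$.
\end{definition}
Projections are the extreme points of $\{A:0\preceq A\preceq I\}$, and hence
\begin{equation}\label{quad}
\E|\x^TA\x-\tr A|\le d\,\Delta(\x)\|A\|\qquad\text{for all }A\succeq0 .
\end{equation}

\begin{definition}[Stein seminorm]
Let $\x$ be isotropic with characteristic function $\varphi_\x$, and put
\[
b(w)=\nabla\varphi_\x(w)+\varphi_\x(w)w=\E\,(i\x+w)e^{i\ip{\x}{w}}\in\mathbb C^d .
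\]
The Stein seminorm of $h\in\R^d$ is
\[
\|h\|_\x=\sup_{w\in\R^d}\frac{|\ip{b(w)}{h}|}{(1+\|w\|_2)^2}.
\]
\end{definition}
This seminorm measures the error in Gaussian integration by parts along $h$, and it vanishes when $\x$ is standard normal. By \eqref{bessel}, $\|b(w)\|_2\le1+\|w\|_2$, so $\|h\|_\x\le\|h\|_2$. If the coordinates of $\x$ are independent and centered, then $\|h\|_\x\le\frac32\max_j\E|x_j|^3\,\|h\|_\infty$; see Appendix \ref{app}.

\subsection{Geometry.}

The Gaussian mean width of $T\subseteq\R^d$ is $\omega(T)=\E\sup_{t\in T}\ip{\g}{t}$. The descent cone $D(\Theta,\theta)$ is the cone generated by $\Theta-\theta$.

\section{Main results.}

We consider sequences of problems indexed by $d\to\infty$. All laws, sets and sample sizes may depend on $d$. Except in Theorem \ref{thm:struct}, we assume the following.
\begin{enumerate}
\item[(A1)] The vector $\x$ is isotropic. The variables $y^2$ and $\ip{\x}{v}^2$, for all $v\in\Sp^{d-1}$ and all $d$, form a uniformly integrable family.
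\item[(A2)] $m\ge\gamma d$ for a fixed $\gamma>0$.
\end{enumerate}
A uniform bound on moments of some order larger than two implies the integrability in (A1). Unless stated otherwise, $y$ may depend on $\x$ in an arbitrary way.

\subsection{Description of the Gaussian counterpart.}

Set
\[
\bar\theta=\E\, y\x,\qquad \sigma^2=\E y^2-\|\bar\theta\|_2^2,\qquad \y^G=\G\bar\theta+\sigma\mathbf h .
\]
Thus $(\G,\y^G)$ is a sample of size $m$ from the Gaussian linear model with the same second moments as $(\x,y)$. Given a nonempty bounded set $\Theta$ and any penalty $\rho:\Theta\to[0,\infty)$, define
\[
\cL(\Theta,\rho)=\inf_{\theta\in\Theta}\Big[\frac1m\|\y-\X\theta\|_2^2+\rho(\theta)\Big],\qquad
\cL^G(\Theta,\rho)=\inf_{\theta\in\Theta}\Big[\frac1m\|\y^G-\G\theta\|_2^2+\rho(\theta)\Big].
\]
Both are continuous functions of the data, whatever $\Theta$ and $\rho$ are.

\subsection{Performance guarantees.}

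\begin{theorem}[Universality]\label{thm:univ}
\hfill
\begin{enumerate}
\item[(a)] If $\Delta(\x)\to0$, then for every $R>0$
\begin{equation}\label{univ}
\sup_{\Theta\subseteq RB_2^d}\ \sup_{\rho}\ \E\big|\cL(\Theta,\rho)-\E\cL^G(\Theta,\rho)\big|\longrightarrow0 .
\end{equation}
\item[(b)] Conversely, suppose that $m=O(d)$ and that \eqref{univ} holds for $R=1$ when $y$ is a random sign independent of $\x$. Then $\Delta(\x)\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\hfill
\begin{enumerate}
\item The theorem also locates the minimizers. Suppose that a subset $\Theta'\subseteq\Theta$ satisfies $\E\cL^G(\Theta',\rho)\ge\E\cL^G(\Theta,\rho)+c$ for a fixed $c>0$. Then, with probability tending to one, no minimizer of the original problem lies in $\Theta'$.
\item A design $\Sigma^{1/2}\x$ with bounded $\|\Sigma\|$ is covered by passing to the set $\Sigma^{1/2}\Theta$.
\item Assumption (A2) cannot be dropped. Let $m\to\infty$, $m=o(d)$ and $\x=(\mu\g,\mathbf h)$, where $\g\in\R^m$ and $\mu^2$ is a fixed bounded non-constant variable with mean one. Then $\Delta(\x)\to0$, but part (b), applied in dimension $m$, shows that \eqref{univ} fails.
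\item Our proof gives no useful rate of convergence in \eqref{univ}.
\end{enumerate}
\end{remark}

The next result gives the exact error of the estimator \eqref{lasso}. No truncation of the data is needed.

\begin{theorem}[Exact error]\label{thm:error}
Assume that $\Delta(\x)\to0$ and $\liminf\sigma>0$. Let $\Theta$ be closed and convex, and let $\theta_0\in\Theta$ satisfy $\|\theta_0-\bar\theta\|_2\to0$. Put $\omega=\omega(D(\Theta,\theta_0)\cap B_2^d)$ and suppose that $\limsup\omega^2/m<1$. Let $r_*$ be the minimizer over $r\ge0$ of
\[
\Phi(r)=\sqrt{\sigma^2+r^2}-\frac{\omega\big((\Theta-\theta_0)\cap rB_2^d\big)}{\sqrt m}.
\]
Then for every $\eps>0$, with probability tending to one, problem \eqref{lasso} has a solution and every solution satisfies $\big|\|\widehat\theta-\theta_0\|_2-r_*\big|<\eps$. Moreover,
\[
r_*\le\frac{\sigma\,\omega}{\sqrt{m-\omega^2}},
\]
with equality when $\Theta-\theta_0$ is a cone.
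\end{theorem}

Both theorems rely on the following non-asymptotic fact, which requires no tail assumption.

\begin{theorem}[Exceptional directions]\label{thm:struct}
Let $\x\in\R^d$ be isotropic and let $\eps\in(0,1)$. If $\Delta(\x)+1/d\le\exp(-10/\eps^3)$, then there is a nonempty set $\cA\subseteq\Sp^{d-1}$ with $|\cA|\le e^{\eps d}$ such that
\[
\|h\|_\x\le\max_{v\in\cA}|\ip{v}{h}|+\eps\|h\|_2\qquad\text{for all }h\in\R^d .
\]
\end{theorem}

In model \eqref{model}, least squares estimates $\bar\theta$, which need not be parallel to $\theta_*$. Some restriction on the signal is unavoidable: one-bit measurements with a Bernoulli design cannot distinguish certain very sparse vectors \cite{ALPV}. The Stein seminorm takes over the role played in \cite{ALPV} by $\|\theta_*\|_\infty$.

\begin{corollary}[Single index model]\label{cor:sim}
Let \eqref{model} hold, with $f$ and the law of $\delta$ not depending on $d$, and with each $f(\cdot,\delta)$ continuous almost everywhere. If $\E\x=0$ and $\|\theta_*\|_\x\to0$, then
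\[
\|\bar\theta-\eta\theta_*\|_2\to0,\qquad \eta\to\E\, gf(g,\delta),\qquad \sigma^2+\eta^2\to\E f(g,\delta)^2,
\]
where $g\sim N(0,1)$. Hence Theorem \ref{thm:error} can be used with $\theta_0=\eta\theta_*$, and the error is asymptotically the same as for Gaussian measurements.
\end{corollary}

\begin{remark}
If $\Delta(\x)\to0$, the condition $\|\theta_*\|_\x\to0$ holds for typical structured signals. Fix the support and the magnitudes of the entries of $\theta_*$, with $\|\theta_*\|_\infty\le K/\sqrt d$, and draw the signs at random. By Hoeffding's inequality, $\PP(\max_{v\in\cA}|\ip{v}{\theta_*}|>u)\le2|\cA|e^{-u^2d/(2K^2)}$. So $\|\theta_*\|_\x$ is small for all but an exponentially small fraction of the sign patterns. For $\theta_*$ uniform on the sphere, the vanishing of the bias goes back to Hall and Li \cite{HaLi}.
\end{remark}

Taking $y=0$ gives the geometric statements behind recovery from linear measurements.

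\begin{corollary}[Escape theorem and phase transition]\label{cor:pt}
Assume that $\Delta(\x)\to0$.
\begin{enumerate}
\item[(i)] For any nonempty sets $T\subseteq\Sp^{d-1}$,
\[
\inf_{t\in T}\|\X t\|_2\ge\sqrt m-\omega(T)-o_P(\sqrt m).
\]
\item[(ii)] If $T=C\cap\Sp^{d-1}$ for a closed convex cone $C$, and $\liminf\omega(T)^2/m>1$, then $\inf_{t\in T}\|\X t\|_2=o_P(\sqrt m)$.
\item[(iii)] In the setting of (ii), suppose also that, for a fixed $c>0$, the cone contains a ball of radius $c$ centered at a unit vector, and that $\min_{u\in\Sp^{m-1}}\|\X^Tu\|_2\ge c\sqrt m$ with probability tending to one. Then $\PP(C\cap\ker\X\neq\{0\})\to1$.
\end{enumerate}
\end{corollary}

When $C$ is a descent cone, (i) gives exact and stable recovery above the Gaussian threshold, and (ii) shows that stability is lost below it. Under the extra conditions in (iii), exact recovery fails as well. Note that the converse in Theorem \ref{thm:univ} concerns the values $\cL$. The kernel of $\X$ alone is insensitive to rescaling of the rows.

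\subsection{Examples.}\label{sec:ex}

The following designs satisfy (A1) and $\Delta(\x)\to0$; the verification is in Appendix \ref{app}.

\medskip\noindent\textbf{Log-concave measurements.} Every isotropic log-concave law is covered. So is every isotropic law with a bounded Poincar\'e constant.

\medskip\noindent\textbf{Rank-one measurements of a matrix.} Let $\x=\x'\otimes\x''$, where the factors are independent and isotropic, their marginals have bounded moments of some order $p>2$, and $\Delta(\x')+\Delta(\x'')\to0$. Then nuclear norm minimization has the Gaussian threshold for stable recovery, although low-rank directions have non-normal marginals even when the factors are Gaussian.

\medskip\noindent\textbf{Four-wise independent signs.} One may take for $\x$ a random word of a binary linear code with dual distance at least five. Thus $O(\log d)$ random bits per measurement suffice to reach the Gaussian threshold for every convex structure.

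\medskip\noindent\textbf{Entries with finite variance.} Let the entries of $\X$ be i.i.d. with a fixed law of mean zero and variance one. Let $\theta_*$ have $s$ nonzero entries, and let $s/d$ and $m/d$ have limits in $(0,1)$. The descent cone of the $\ell_1$ norm at $\theta_*$ contains the ball of radius $\sqrt{s/d}$ around $-\mathrm{sign}(\theta_*)/\sqrt s$. Part (i) of Corollary \ref{cor:pt}, applied to $\X^T$ and $\Sp^{m-1}$, gives the other hypothesis of part (iii). Hence basis pursuit succeeds above the Donoho--Tanner curve and fails below it, with no moment assumption beyond the variance.

\medskip\noindent\textbf{Spherically symmetric measurements.} If $\x$ is spherically symmetric, pass as in \cite{GMW} to $\widetilde U=\sqrt d\,\x/\|\x\|_2$ and $q=\|\x\|_2\,y/\sqrt d$. Then $\Delta(\widetilde U)\to0$ and $\E q\widetilde U=\eta\theta_*$. If $q^2$ is uniformly integrable, Theorem \ref{thm:error} applies to the pair $(\widetilde U,q)$ with $\theta_0=\eta\theta_*$, for every signal and every link.

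\section{Proofs.}

\subsection{Preliminaries.}

We use two results on Gaussian matrices.

\begin{lemma}[\cite{Go,TOH}]\label{lem:gordon}
Let $T\subset\R^n$ be compact and let $\G$ be $m\times n$. With $\g\in\R^n$ and $\mathbf h\in\R^m$, put $A=\min_{t\in T}\|\G t\|_2$ and $B=\min_{t\in T}(\|t\|_2\|\mathbf h\|_2-\ip{\g}{t})_+$. Then $\PP(A<c)\le2\PP(B\le c)$ for all $c$. If $T$ is convex, then also $\PP(A>c)\le2\PP(B\ge c)$.
\end{lemma}

\begin{lemma}[\cite{ALMT}, Theorem I and Proposition 10.2]\label{lem:almt}
Let $C\subseteq\R^d$ be a closed convex cone and let $\G$ be $m\times d$. If $\omega(C\cap\Sp^{d-1})^2\ge m+\sqrt{8d\log(4/p)}$ for some $p\in(0,1)$, then $\PP(C\cap\ker\G\ne\{0\})\ge1-p$.
\end{lemma}

We also use the following standard facts \cite{BoLM}. For $r\le1$, the ball and the sphere of $\R^n$ have $r$-nets with at most $(3/r)^n$ points. The Gaussian Poincar\'e inequality states that $\Var F(\g)\le\E\|\nabla F(\g)\|_2^2$. For i.i.d. isotropic $\z_i\in\R^n$, symmetrization and contraction give
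\begin{equation}\label{l1}
\E\sup_{h\in B_2^n}\frac1m\sum_{i=1}^m|\ip{\z_i}{h}|\le1+4\sqrt{n/m}.
\end{equation}
Finally, let $F_1,\dots,F_J$ be functions of $m$ independent variables, each changing by at most $K/m$ when one variable is changed. The bounded differences inequality gives
\begin{equation}\label{bd}
\E\max_{j\le J}|F_j-\E F_j|\le K\sqrt{\log(2J)/(2m)}.
\end{equation}

\subsection{Roadmap of the proof of Theorem \ref{thm:univ}(a).}\label{sec:road}

Here we deduce the theorem from four lemmas, which are proved in Sections \ref{sec:struct} and \ref{sec:compare}.

\medskip\noindent\emph{Reduction to a homogeneous problem.} We may assume $\inf\rho=0$, so that $\E\cL$ and $\E\cL^G$ are uniformly bounded. Add to $y$ an independent $N(0,\eps^2)$ variable. By the inequality $(u+v)^2\le(1+\eps)u^2+(1+1/\eps)v^2$, used in both directions, this changes $\cL$ and $\cL^G$ by $O(\eps)$ in $L_1$. It therefore suffices to treat the case where $\sigma$ is bounded away from zero.

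Put $n=d+1$, $\xi=(y-\ip{\x}{\bar\theta})/\sigma$ and $\z=(\x,\xi)$. This vector is isotropic, and its squared marginals are uniformly integrable. Splitting a projection of $\R^n$ into blocks and using \eqref{quad} gives $n\Delta(\z)\le d\Delta(\x)+4$, so $\Delta(\z)\to0$. Moreover $y-\ip{\x}{\theta}=\ip{\z}{t}$ with $t=(\bar\theta-\theta,\sigma)$, and the Gaussian counterpart is obtained by replacing $\z$ with $\g$.

For a matrix $\Z$ with rows $\z_i^T$, a nonempty set $S\subseteq B_2^n$ and a penalty $\rho$, write
\[
V(\Z;S)=\inf_{t\in S}\Big[\frac1m\|\Z t\|_2^2+\rho(t)\Big],\qquad
V_K(\Z;S)=\inf_{t\in S}\Big[\frac1m\sum_{i=1}^m\big(\ip{\z_i}{t}^2\wedge K\big)+\rho(t)\Big].
\]
After rescaling, and adjusting $\gamma$ so that $m\ge\gamma n$, we must show that
\begin{equation}\label{goal}
\E|V(\Z;T)-\E V(\G;T)|\to0\quad\text{uniformly in }T\subseteq B_2^n\text{ and }\rho .
\end{equation}

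\medskip\noindent\emph{Comparison on each cell.} For $a\in\Sp^{n-1}$, define the isotropic vector
\[
\z^a=\ip{\z}{a}a+(I-aa^T)\g,
\]
which is Gaussian in all directions orthogonal to $a$. Let $\Z^a$ have $m$ independent rows with this law.

Fix $\eps>0$. By uniform integrability there is $K\ge1$ such that $\E(\ip{\z'}{t}^2-K)_+\le\eps$ for all $n$, all $t\in B_2^n$, and $\z'$ equal to $\z$, $\g$ or any $\z^a$. By Lemma \ref{lem:trunc}, $\E|V-V_K|\le\eps$ for each of the corresponding matrices and every set.

Let $R_0$ and $\eps_0$ be the numbers that Lemma \ref{lem:lind} associates with $K,\gamma,\eps$. For large $n$, Lemma \ref{lem:part} splits $T$ into $J\le e^{o(n)}$ nonempty sets $T_j$, with unit vectors $a_j$, such that Lemma \ref{lem:lind} applies to $\z$ and $\z^{a_j}$ on $T_j$. Consecutive terms of the list
\[
\E V_K(\Z;T_j),\quad \E V_K(\Z^{a_j};T_j),\quad \E V(\Z^{a_j};T_j),\quad \E V(\G;T_j),\quad \E V_K(\G;T_j)
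\]
then differ by at most $\eps$, by Lemmas \ref{lem:lind}, \ref{lem:trunc}, \ref{lem:rot} and \ref{lem:trunc} respectively. Hence
\[
\big|\min_j\E V_K(\Z;T_j)-\min_j\E V_K(\G;T_j)\big|\le4\eps .
\]

\medskip\noindent\emph{Combining the cells.} We have $V_K(\Z;T)=\min_jV_K(\Z;T_j)$ and $\log J=o(m)$. So \eqref{bd} gives, for large $n$,
\[
\E\big|V_K(\Z;T)-\min_j\E V_K(\Z;T_j)\big|\le\eps,
\]
and the same holds for $\G$. Removing the truncation on both sides, we get $\E|V(\Z;T)-\E V(\G;T)|\le8\eps$ once $n$ exceeds a threshold that does not depend on $T$ or $\rho$. This proves \eqref{goal}. \qed

\subsection{Exceptional directions.}\label{sec:struct}

The idea is that $b(w)$ can be recovered from a very noisy observation of $w$. Such an observation carries little information, so $b$ takes few essentially different values. The Hessian estimate below is in the spirit of \cite{BCG}. The counting by Gaussian shifts comes from the proof of the dual Sudakov inequality; see also \cite{La}. Gradient sets of small entropy play a similar role in \cite{CD}.

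\begin{lemma}\label{lem:smooth}
Let $\x\in\R^d$ be isotropic, $M\ge1$ and $s=M/\sqrt d$. If $\|w\|_2\le M$, then
\[
\E\big\|b(w+s\g)-e^{-M^2/2}b(w)\big\|_2^2\le20M^4\big(\Delta(\x)+1/d\big).
\]
\end{lemma}
\begin{proof}
Write $\Delta=\Delta(\x)$. The map $b$ is continuously differentiable, with Jacobian
\[
Db(v)=-\E(\x\x^T-I)e^{i\ip{\x}{v}}+v\,\nabla\varphi_\x(v)^T .
\]
For a real random variable $|U|\le1$, let $N=\E\,U(\x\x^T-I)$. Isotropy gives $\|N\|\le2$. If $P_+$ and $P_-$ project onto the positive and negative eigenspaces of $N$, then
\[
\|N\|_*=\tr P_+N-\tr P_-N\le2d\Delta .
\]
So $\|N\|_F^2\le\|N\|\|N\|_*\le4d\Delta$. Apply this to the cosine and the sine of $\ip{\x}{v}$, and note that $\|\nabla\varphi_\x\|_2\le1$ by \eqref{bessel}. We obtain $\|Db(v)\|_F^2\le16d\Delta+2\|v\|_2^2$. Since $\E\|w+s\g\|_2^2\le2M^2$, the Poincar\'e inequality, applied coordinatewise, gives
\begin{equation}\label{variance}
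\E\|b(w+s\g)-\E b(w+s\g)\|_2^2\le s^2(16d\Delta+4M^2)=16M^2\Delta+4M^4/d .
\end{equation}

To compute the mean, integrate over $\g$ first:
\[
\E b(w+s\g)=\E\big(i(1+s^2)\x+w\big)e^{i\ip{\x}{w}}e^{-s^2\|\x\|_2^2/2}.
\]
Let $W=e^{-s^2\|\x\|_2^2/2}-e^{-M^2/2}$. Then $|W|\le1$ and $|W|\le\frac{s^2}2\big|\|\x\|_2^2-d\big|$, so $\E W^2\le M^2\Delta/2$. By \eqref{bessel},
\[
\|\E b(w+s\g)-e^{-M^2/2}b(w)\|_2\le s^2+(1+M)(\E W^2)^{1/2}.
\]
The square of the right side is at most $2M^4/d^2+4M^4\Delta$. Adding \eqref{variance} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:struct}]
Put $M^2=2/\eps^3$ and $s=M/\sqrt d$, and note that $1/\eps\le M$. Let $b(w_1),\dots,b(w_J)$ be a maximal subset of $\{b(w):\|w\|_2\le1/\eps\}$ with pairwise distances greater than $\eps/2$. The sets
\[
\Omega_j=\{v\in\R^d:\ \|e^{M^2/2}b(v)-b(w_j)\|_2\le\eps/4\}
\]
are disjoint. By Lemma \ref{lem:smooth} and Markov's inequality,
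\[
\PP(w_j+s\g\notin\Omega_j)\le320\,\eps^{-2}M^4e^{M^2}\big(\Delta(\x)+1/d\big)\le1280\,\eps^{-8}e^{-8/\eps^3}\le\tfrac12 .
\]
The density of $N(w_j,s^2I)$ with respect to $N(0,s^2I)$ has second moment $e^{\|w_j\|_2^2/s^2}\le e^{\eps d/2}$. By the Cauchy--Schwarz inequality,
\[
\tfrac14\le\PP(w_j+s\g\in\Omega_j)^2\le e^{\eps d/2}\,\PP(s\g\in\Omega_j).
\]
Summing over $j$ gives $J\le4e^{\eps d/2}$.

Let $\cA$ consist of the nonzero real and imaginary parts of the vectors $b(w_j)$, normalized to unit length. If there are none, take any one unit vector. Since $d\ge10/\eps^3$, we have $|\cA|\le8e^{\eps d/2}\le e^{\eps d}$.

Fix $h$ and put $\mu=\max_{v\in\cA}|\ip{v}{h}|\le\|h\|_2$. If $\|w\|_2\le1/\eps$, choose $j$ with $\|b(w)-b(w_j)\|_2\le\eps/2$. Then
\[
|\ip{b(w)}{h}|\le\|b(w_j)\|_2\,\mu+\tfrac\eps2\|h\|_2\le(1+\|w\|_2)\mu+\eps\|h\|_2 .
\]
If $\|w\|_2>1/\eps$, then $|\ip{b(w)}{h}|\le(1+\|w\|_2)\|h\|_2\le\eps(1+\|w\|_2)^2\|h\|_2$. In both cases, division by $(1+\|w\|_2)^2$ gives the claim.
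\end{proof}

A direction of small Stein seminorm has a nearly normal marginal, which is nearly independent of each orthogonal marginal.

\begin{lemma}\label{lem:ode}
If $\x$ is isotropic and $\ip{w}{h}=0$, then
\[
\big|\varphi_\x(w+h)-\varphi_\x(w)e^{-\|h\|_2^2/2}\big|\le(1+\|w+h\|_2)^2\|h\|_\x .
\]
\end{lemma}
\begin{proof}
The function $F(s)=e^{(s^2-1)\|h\|_2^2/2}\varphi_\x(w+sh)$ has derivative $e^{(s^2-1)\|h\|_2^2/2}\ip{b(w+sh)}{h}$. Integrate over $[0,1]$ and use $\|w+sh\|_2\le\|w+h\|_2$.
\end{proof}

We now partition the ball by an energy increment argument, as in the weak regularity lemma \cite{FK}.

\begin{lemma}\label{lem:part}
Let $\z\in\R^n$ be isotropic with $\Delta(\z)\to0$, and fix $R_0\ge1$ and $\eps_0\in(0,1)$. For large $n$, the ball $B_2^n$ can be partitioned into $e^{o(n)}$ cells such that each cell $S$ has a unit vector $a$ with
\[
|\varphi_\z(w)-\varphi_{\z^a}(w)|\le\eps_0\qquad\text{for all }w\in R_0\conv(S\cup-S).
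\]
\end{lemma}
\begin{proof}
Put $\tau=\eps_0/(3R_0(1+R_0)^2)$ and $k=1+\lceil\tau^{-2}\rceil$. Apply Theorem \ref{thm:struct} with $\eps$ tending to zero slowly enough. For large $n$ we get a set $\cA$ with $|\cA|\le e^{o(n)}$ and $\|h\|_\z\le\max_{v\in\cA}|\ip{v}{h}|+\tau\|h\|_2$ for all $h$. For each nonzero subspace $F$ spanned by at most $k$ elements of $\cA$, fix a $\tau$-net of its unit sphere. Together these nets have at most $|\cA|^k(3/\tau)^k=e^{o(n)}$ points.

Given $t\in B_2^n$, start with the span $F$ of one element of $\cA$, and let $P_F$ be the projection onto $F$. While some $v\in\cA$ has $|\ip{v}{t-P_Ft}|>\tau$, add $v$ to $F$. Each step increases $\|P_Ft\|_2^2$ by more than $\tau^2$, so the process stops with at most $k$ spanning vectors. At that point $\|t-P_Ft\|_\z\le2\tau$.

Choose $a=a(t)$ in the net of $F$ within distance $\tau$ of $P_Ft/\|P_Ft\|_2$, or arbitrarily if $P_Ft=0$. Since $a\in F$, the projection of $P_Ft$ onto the line through $a$ is $\ip{t}{a}a$. Hence $\|P_Ft-\ip{t}{a}a\|_2\le\tau$, and
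\[
\|(I-aa^T)t\|_\z\le3\tau .
\]
The cells are the level sets of $t\mapsto a(t)$. If $S$ is the cell of $a$ and $w\in R_0\conv(S\cup-S)$, then $\|w\|_2\le R_0$, and $h=(I-aa^T)w$ satisfies $\|h\|_\z\le3R_0\tau$. Since $\varphi_{\z^a}(w)=\varphi_\z(w-h)e^{-\|h\|_2^2/2}$, Lemma \ref{lem:ode} completes the proof.
\end{proof}

\subsection{Truncation and replacement of rows.}\label{sec:compare}

With heavy tails, the loss and its truncation are not uniformly close. Their minima nevertheless are.

\begin{lemma}\label{lem:trunc}
If the rows of $\Z$ are independent copies of $\z$, then $V_K(\Z;S)\le V(\Z;S)$ and
\[
\E\big[V(\Z;S)-V_K(\Z;S)\big]\le\sup_{t\in S}\E(\ip{\z}{t}^2-K)_+ .
\]
\end{lemma}
\begin{proof}
Let $V^{(i)}$ be the value when only the first $i$ terms are truncated, so that $V^{(0)}=V$ and $V^{(m)}=V_K$. Fix $i\ge1$. Let $H(t)$ be $m\rho(t)$ plus the terms of all rows other than $i$, truncated for the rows before $i$. Then
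\[
mV^{(i-1)}=\inf_{t\in S}[H(t)+\ip{\z_i}{t}^2],\qquad mV^{(i)}=\min\big(mV^{(i-1)},\ \inf H+K\big).
\]
Consequently, for every $t\in S$,
\[
0\le m(V^{(i-1)}-V^{(i)})\le H(t)-\inf H+(\ip{\z_i}{t}^2-K)_+ .
\]
The function $H$ does not depend on $\z_i$. Take the expectation over $\z_i$, and then let $H(t)$ tend to $\inf H$. Summing over $i$ gives the result.
\end{proof}

The next lemma is a Lindeberg argument with polynomial approximation, of the kind used in \cite{MS}.

\begin{lemma}\label{lem:lind}
For all $K\ge1$ and $\gamma,\eps>0$ there are $R_0\ge1$ and $\eps_0\in(0,1)$ with the following property. Let $m\ge\gamma n$ and $S\subseteq B_2^n$. Let $\z,\z'\in\R^n$ be isotropic with $|\varphi_\z-\varphi_{\z'}|\le\eps_0$ on $R_0\conv(S\cup-S)$. Then, for every penalty, the matrices $\Z,\Z'$ with independent rows of these laws satisfy
\[
|\E V_K(\Z;S)-\E V_K(\Z';S)|\le\eps .
\]
\end{lemma}
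\begin{proof}
All parameters chosen below depend only on $K,\gamma,\eps$. Put $\ell(u)=u^2\wedge K$, a $2\sqrt K$-Lipschitz function.

Split $S$ into at most $(3/r)^n$ parts of diameter at most $2r$. Let $\mathcal N$ contain one point $t$ from each part, and let $\bar\rho(t)$ be the infimum of $\rho$ on that part. By \eqref{l1}, replacing $(S,\rho)$ with $(\mathcal N,\bar\rho)$ changes $\E V_K$ by at most $4r\sqrt K(1+4\gamma^{-1/2})$. Choose $r\le1$ so that this is at most $\eps/6$. Next put
\[
F(\Z)=-\frac1{\beta m}\log\sum_{t\in\mathcal N}\exp\Big(-\beta\sum_{i=1}^m\ell(\ip{\z_i}{t})-\beta m\bar\rho(t)\Big).
\]
This differs from the minimum over $\mathcal N$ by at most $\log(3/r)/(\beta\gamma)$. Choose $\beta$ so that this too is at most $\eps/6$. It remains to show that $|\E F(\Z)-\E F(\Z')|\le\eps/3$.

Replace the rows one at a time. At step $i$, the other rows determine a probability measure $\nu$ on $\mathcal N$, proportional to the summands above with row $i$ omitted. Row $i$ enters $F$ only through the term $-(\beta m)^{-1}\log\int\psi(\ip{\z_i}{t})\,d\nu(t)$, where $\psi=e^{-\beta\ell}$. So it is enough to prove, for every fixed $\nu$, that
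\begin{equation}\label{onestep}
\Big|\E\log\int\psi(\ip{\z}{t})\,d\nu(t)-\E\log\int\psi(\ip{\z'}{t})\,d\nu(t)\Big|\le\beta\eps/3 .
\end{equation}

The function $\psi$ is even and continuous, with values in $I_0=[e^{-\beta K},1]$. Extend its restriction to $[-L,L]$ periodically. A suitable Fej\'er mean $\widetilde\psi$ of this extension is a trigonometric polynomial with values in $I_0$ and with $|\psi-\widetilde\psi|\le L^{-2}$ on $[-L,L]$. By Chebyshev's inequality, $\E|\psi-\widetilde\psi|(\ip{\z}{t})\le2L^{-2}$ for $t\in B_2^n$, and likewise for $\z'$.

The logarithm is Lipschitz on $I_0$, and it can be approximated uniformly there by a polynomial $p$. Choose $L$ and $p$ so that replacing $(\log,\psi)$ with $(p,\widetilde\psi)$ changes each expectation in \eqref{onestep} by at most $\beta\eps/9$. Expanding, with $k=\deg p$, gives a finite sum
\[
\E\, p\Big(\int\widetilde\psi(\ip{\z}{t})\,d\nu(t)\Big)=\sum_\alpha c_\alpha\int\varphi_\z(u_{\alpha1}t_1+\dots+u_{\alpha k}t_k)\,d\nu^{\otimes k},
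\]
whose coefficients and frequencies depend only on $p$ and $\widetilde\psi$. The same formula holds for $\z'$. Now \eqref{onestep} follows if $R_0\ge\max_\alpha\sum_j|u_{\alpha j}|$ and $\eps_0\sum_\alpha|c_\alpha|\le\beta\eps/9$.
\end{proof}

The one remaining non-Gaussian direction is removed by a rotation. This is the step in which the quadratic form of the loss is essential.

\begin{lemma}\label{lem:rot}
In the setting of Section \ref{sec:road}, $\E V(\Z^a;S)-\E V(\G;S)\to0$ uniformly in $a$, $S\subseteq B_2^n$ and $\rho$.
\end{lemma}
\begin{proof}
In distribution, both matrices have the form $\zeta a^T+\G(I-aa^T)$, where $\zeta\in\R^m$ is independent of the second term. Its coordinates are independent copies of $\ip{\z}{a}$ in one case and standard normal in the other. Left multiplication by an orthogonal matrix preserves $V$ and the law of the second term. So we may replace $\zeta$ with $\|\zeta\|_2e_1$ without changing $\E V$.

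Put $A=\sqrt m\,e_1a^T+\G(I-aa^T)$ and $D=\big|\|\zeta\|_2-\sqrt m\big|$. The resulting value differs from $V(A;S)$ by at most $(D^2+2D\|A\|)/m$. We have $\E\|A\|^2=O(m)$. The law of large numbers for a uniformly integrable family gives $\E D^2\le\E\big|\|\zeta\|_2^2-m\big|=o(m)$, uniformly in $a$. Thus both expectations equal $\E V(A;S)+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}(b).}

We use ridge regression on subspaces and a resolvent argument close to that of \cite{Ya}. Choose a projection $P$ of rank $k\ge1$ with $\E\big|\|P\x\|_2^2-k\big|\ge d\Delta(\x)/2$. Regard $u_i=P\x_i$ as isotropic vectors in $\R^k$, and let $U$ be the matrix with rows $u_i^T$. Fix $\lambda\ge1$. Let $\Theta$ be the unit ball of the range of $P$, and let $\rho(\theta)=\lambda\|\theta\|_2^2$.

The unconstrained ridge solution has norm at most $\|\y\|_2/(2\sqrt{\lambda m})$. So the norm constraint is inactive when $\y$ is a vector of signs, and
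\[
\cL=m^{-1}\y^T\big(I+UU^T/(\lambda m)\big)^{-1}\y .
\]
In the Gaussian model the same formula holds unless $\|\mathbf h\|_2>2\sqrt m$, and this event contributes $o(1)$ to the expectation. Put
\[
\widehat\Sigma=\frac1m\sum_{i\ge2}u_iu_i^T,\qquad Q=\frac1m\,u_1^T(\lambda I+\widehat\Sigma)^{-1}u_1 .
\]
We compute the trace of $(I+UU^T/(\lambda m))^{-1}$ in two ways. Its first diagonal entry is $1/(1+Q)$. The trace also equals $m-k+\lambda\tr(\lambda I+U^TU/m)^{-1}$, and removing one row changes the last trace by at most $1/\lambda$. Hence
\begin{equation}\label{two}
\E\cL=\E\frac1{1+Q}=1-\frac km+\lambda\,\E Q+o(1).
\end{equation}
The same relations hold, up to $o(1)$, for $\cL^G$ and the Gaussian version $Q^G$ of $Q$.

We have $\Var Q^G\to0$. Indeed, its conditional variance given $\widehat\Sigma$ is at most $2k/(\lambda m)^2$, and its conditional mean changes by $O(1/m)$ when one row is changed. By \eqref{univ} and \eqref{two}, $\E Q=\E Q^G+o(1)$ and
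\[
\E\frac1{1+Q}=\E\frac1{1+Q^G}+o(1)=\frac1{1+\E Q}+o(1).
\]
Now $\E Q\le k/(\lambda m)$ is bounded, and
\[
\E\frac1{1+Q}-\frac1{1+\E Q}=\frac1{(1+\E Q)^2}\,\E\frac{(Q-\E Q)^2}{1+Q}\ge\frac{(\E|Q-\E Q|)^2}{(1+\E Q)^3}.
\]
So $\E|Q-\E Q|\to0$. Finally,
\[
\|u_1\|_2^2/m-\lambda Q=m^{-1}u_1^T\widehat\Sigma(\lambda I+\widehat\Sigma)^{-1}u_1
\]
is nonnegative, with mean at most $k/(\lambda m)\le1/(\lambda\gamma)$. Therefore $\limsup m^{-1}\E\big|\|u_1\|_2^2-k\big|\le2/(\lambda\gamma)$. Since $\lambda$ is arbitrary and $m=O(d)$, we conclude that $\Delta(\x)\to0$. \qed

\subsection{Proofs of Theorem \ref{thm:error} and the corollaries.}

\begin{lemma}\label{lem:aux}
Assume that $\Delta(\x)\to0$ and $\|\theta_0-\bar\theta\|_2\to0$. For uniformly bounded nonempty compact sets $S\subset\R^d$, put
\[
\cM(S)=\E\min_{v\in S}\Big(\sqrt{\sigma^2+\|v\|_2^2}-\ip{\g}{v}/\sqrt m\Big)_+ .
\]
Then $m^{-1/2}\min_{v\in S}\|\y-\X(\theta_0+v)\|_2\ge\cM(S)-o_P(1)$. If $S$ is convex, the left side equals $\cM(S)+o_P(1)$.
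\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:univ}(a) to the original model and to its Gaussian counterpart. The two minima are within $o_P(1)$ of the same deterministic number, so it suffices to treat the Gaussian model. There the residual is $[-\G,\mathbf h]\,t$ with $t=(v+\theta_0-\bar\theta,\sigma)$. Apply Lemma \ref{lem:gordon} to the set of these $t$. Since $\|\mathbf h\|_2/\sqrt m\to1$ in probability and $\|\g\|_2=O_P(\sqrt m)$, the variable $B/\sqrt m$ is within $o_P(1)$ of the minimum in the definition of $\cM(S)$. That minimum is an $O(m^{-1/2})$-Lipschitz function of $\g$, so it equals $\cM(S)+o_P(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:error}]
Put $\alpha=\omega/\sqrt m$ and
\[
W(r)=m^{-1/2}\max\{\ip{\g}{v}:\ v\in\Theta-\theta_0,\ \|v\|_2\le r\}.
\]
The function $\E W$ is concave and nondecreasing, with $0\le\E W(r)\le\alpha r$. Hence it is $\alpha$-Lipschitz. It follows that $\Phi$ is nonnegative and strictly convex, and that it increases for $r>\sigma\alpha/\sqrt{1-\alpha^2}$. This proves the bound on $r_*$. For a cone, $\E W(r)=\alpha r$ and equality holds.

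Let $\eps<1$, and fix a constant $R$ with $R\ge r_*+1$ for all large $d$. Since $\sigma$ is bounded above and below, $\Phi(r)\ge\Phi(r_*)+c(r-r_*)^2$ on $[0,R]$ for a fixed $c>0$. We have $\Var W(r)\le r^2/m$, so monotonicity and a finite grid give $\E\sup_{r\le R}|W(r)-\E W(r)|\to0$. Define
\[
S_0=(\Theta-\theta_0)\cap r_*B_2^d,\qquad S_1=\big\{v\in(\Theta-\theta_0)\cap RB_2^d:\ \big|\|v\|_2-r_*\big|\ge\eps\big\}.
\]
Then $\cM(S_0)\le\Phi(r_*)+o(1)$, and $\cM(S_1)\ge\Phi(r_*)+c\eps^2-o(1)$ if $S_1$ is nonempty. The set $S_0$ is convex. By Lemma \ref{lem:aux}, with probability tending to one, the best point $v_0$ of $S_0$ has strictly smaller loss than every point of $S_1$.

If $v\in\Theta-\theta_0$ and $\|v\|_2>R$, the segment from $v_0$ to $v$ meets $S_1$. By convexity of the loss, $v$ is then also worse than $v_0$. So the minimum is attained, and only at points with $\big|\|v\|_2-r_*\big|<\eps$.
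\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sim}]
The vector $\bar\theta-\eta\theta_*$ is orthogonal to $\theta_*$, so its norm equals $\E\, y\ip{\x}{v}$ for some unit vector $v\perp\theta_*$. By Lemma \ref{lem:ode},
\[
\varphi_\x(s\theta_*+s'v)-e^{-s^2/2}\varphi_\x(s'v)\to0\qquad\text{for all }s,s'\in\R.
\]
Thus every subsequence has a further subsequence along which $(\ip{\x}{\theta_*},\ip{\x}{v})$ converges in law to $(g,\zeta)$, with $g$ standard normal and independent of $\zeta$. Uniform integrability gives $\E\zeta=0$.

By Skorokhod's theorem we may assume that the convergence is almost sure, with $\delta$ independent of all these variables. Then $y\to f(g,\delta)$ almost surely. By (A1), the variables $y\ip{\x}{v}$, $y\ip{\x}{\theta_*}$ and $y^2$ are uniformly integrable. Their means therefore converge to $\E f(g,\delta)\,\E\zeta=0$, to $\E\, gf(g,\delta)$ and to $\E f(g,\delta)^2$.
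\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pt}]
Take $y=0$ and $\theta_0=0$. For (i) we may assume that $T$ is closed, and Lemma \ref{lem:aux} applies with $\cM(T)\ge1-\omega(T)/\sqrt m$. In (ii), Lemma \ref{lem:almt} shows that $\cL^G(T,0)=0$ with probability tending to one. This variable is bounded in $L_2$, so its mean tends to zero, and Theorem \ref{thm:univ}(a) gives the claim.

For (iii), let $v$ be the center of the ball. Fix $\eps\in(0,1)$ with $\liminf(1-\eps)\omega(T)/\sqrt m>1$, and consider the convex set $S=(\eps v+C)\cap B_2^d$. It contains $\eps v+(1-\eps)T$, so
\[
\cM(S)\le\E\Big(1-\frac{\eps\ip{\g}{v}+(1-\eps)\max_{t\in T}\ip{\g}{t}}{\sqrt m}\Big)_+\to0 .
\]
By Lemma \ref{lem:aux}, some $t\in S$ has $\|\X t\|_2=o_P(\sqrt m)$. The hypothesis on $\X^T$ then shows that $t$ is within $o_P(1)$ of $\ker\X$. The cone $C$ contains the ball of radius $\eps c$ around $t$. Hence, with probability tending to one, $\ker\X$ meets the interior of $C$. Since $m<\omega(T)^2\le d$, the kernel is a nonzero subspace, so the intersection contains a nonzero vector.
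\end{proof}

\appendix
\section{Technical results.}\label{app}

We verify the assumptions for the designs of Section \ref{sec:ex}. Throughout, $P$ is a projection of rank $k$ and $v$ is a unit vector.

\medskip\noindent\textbf{Log-concave laws.} The marginals have bounded fourth moments, so $\E\|P\x\|_2^4\le Ck^2$. The vector $P\x$ is isotropic and log-concave in dimension $k$. By the thin-shell theorem \cite{Kl}, $\|P\x\|_2/\sqrt k\to1$ in probability as $k\to\infty$, uniformly over such laws. Hence $\E\big|\|P\x\|_2^2-k\big|\le\eps_kk$ with $\eps_k\to0$, and $\max_{k\le d}\eps_kk=o(d)$.

\medskip\noindent\textbf{Poincar\'e inequality.} If the constant is $K$, then $\Var\|P\x\|_2^2\le4Kd$ and $\Var\ip{\x}{v}^2\le4K$. This covers the uniform law on $\sqrt d\,\Sp^{d-1}$.

\medskip\noindent\textbf{Rank-one measurements.} Let the factors have dimensions $d_1$ and $d_2$. Given $\x''$, the variable $\|P\x\|_2^2$ is a quadratic form in $\x'$ whose matrix $A$ satisfies $0\preceq A\preceq\|\x''\|_2^2I$. In turn, $\tr A$ is a quadratic form in $\x''$ whose matrix lies between $0$ and $d_1I$. Two applications of \eqref{quad} give $\Delta(\x)\le\Delta(\x')+\Delta(\x'')$. If the marginals of the factors have $L_p$ norm at most $K$, conditioning and Minkowski's inequality show that those of $\x$ have $L_p$ norm at most $K^2$.

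\medskip\noindent\textbf{Four-wise independent signs.} Here $\Var\|P\x\|_2^2\le2\|P\|_F^2\le2d$ and $\E\ip{\x}{v}^4\le3$.

\medskip\noindent\textbf{Entries with finite variance.} The off-diagonal part of $\x^TP\x$ has second moment at most $2d$. Split $x_j^2-1$ into a bounded centered variable and a remainder with $L_1$ norm at most $\eps$. This gives $\E|\sum_jP_{jj}(x_j^2-1)|\le C_\eps\sqrt d+\eps d$, so $\Delta(\x)\to0$. Splitting $x_j$ in the same way in $L_2$ writes $\ip{\x}{v}$ as a variable with fourth moment at most $C_\eps$ plus one with variance at most $\eps$. This gives (A1).

\medskip\noindent\textbf{The Stein seminorm of a product law.} Let $\varphi_j$ be the characteristic function of the centered coordinate $x_j$. Taylor's formula gives $|\varphi_j'(u)+u|\le\frac12u^2\E|x_j|^3$ and $|u(\varphi_j(u)-1)|\le u^2$. Since $\E|x_j|^3\ge1$,
\[
|b_j(w)|\le|\varphi_j'(w_j)+w_j\varphi_j(w_j)|\le\tfrac32w_j^2\,\E|x_j|^3 .
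\]
Multiplying by $|h_j|$ and summing over $j$ gives $\|h\|_\x\le\frac32\max_j\E|x_j|^3\,\|h\|_\infty$.

\end{document}
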